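\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\mfX}{\mathfrak X}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calR}{\mathcal R}
\newcommand{\calW}{\mathcal W}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
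\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Motion of primitive coherent configurations]
{The motion of primitive coherent configurations:\\
Babai's Conjecture confirmed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{motion} of a finite structure is the least number of points
moved by a non-identity automorphism. Babai conjectured that a primitive
coherent configuration on $n$ vertices has motion $\Omega(n)$ unless it is
a Cameron scheme, and Eberhard showed that the exceptions must be enlarged
to the \emph{Cameron sandwiches}. We prove the conjecture so amended:
\emph{a primitive coherent configuration of any rank either has motion at
least $\eps_*n$, where $\eps_*>0$ is an absolute constant, or is a Cameron
sandwich.} The proof does not use the Classification of Finite Simple
Groups. It studies how a single automorphism of small support displaces
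the vertices in a suitably chosen Euclidean representation.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{primitive coherent configuration} (PCC) is a coloring of the
ordered pairs of a finite set that has the numerical regularity of the
orbitals of a primitive permutation group. No symmetry is assumed.
Its \emph{rank} is the number of colors, and its \emph{motion} is the
minimal degree of its automorphism group.

Using the Classification of Finite Simple Groups (CFSG), Liebeck and
Saxl~\cite{LS} showed that the primitive groups of degree $n$ and minimal
degree less than $n/3$ all arise from product actions of symmetric groups
on subsets. The orbitals of these groups form the \emph{Cameron schemes}.
Babai conjectured that regularity alone forces a similar conclusion:
\emph{a PCC that is not a Cameron scheme has motion $\Omega(n)$}; see
Problem~(8) in \cite[Sec.~16]{tucker}, and also \cite{kivva4}.
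Eberhard~\cite{eberhard} found further exceptions. They lie between a
tensor power of a Johnson scheme and the corresponding Cameron scheme, and
he named all such configurations \emph{Cameron sandwiches}
(Def.~\ref{def:sandwich}). We show that there are no other exceptions.

\begin{theorem}[Motion Conjecture confirmed]\label{thm:main}
There is an absolute constant $\eps_*>0$ such that every primitive
coherent configuration with $n$ vertices either has motion at least
$\eps_*n$ or is a Cameron sandwich.
\end{theorem}

In other words, one automorphism of small support forces the vertices to
be $d$-tuples of $k$-subsets of an $m$-set, with all of $S_m^d$ acting by
automorphisms. The constant does not depend on the rank. The exceptions
are necessary: in a Cameron sandwich, a transposition in $S_m^d$ moves at
most $2kn/m$ vertices.

We record two consequences. The \emph{thickness} of a group is the
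largest $t$ such that $A_t$ is a quotient of a subgroup.
Wielandt~\cite{wielandt} proved that a permutation group of degree $n$ and
minimal degree $\Omega(n)$ has thickness $O(\log n)$. This gives the
amended form of the thickness part of Babai's conjecture
\cite[Conj.~12.1]{icm}.

\begin{corollary}[Logarithmic thickness]
If a PCC $\mfX$ is not a Cameron sandwich, then $\aut(\mfX)$ has thickness
$O(\log n)$. \hfill$\Box$
\end{corollary}

The second concerns the cost of symmetry breaking
\cite[Sec.~16, Problems (9), (10)]{tucker}. A set of vertices is
\emph{asymmetric} if its setwise stabilizer is trivial.

\begin{corollary}[Cheap asymmetric colorings]
A sufficiently large PCC $\mfX$ that is not a Cameron sandwich has an
asymmetric set of size $O(\log|\aut(\mfX)|)$.
\end{corollary}

\begin{proof}
We may assume $\aut(\mfX)\ne1$. Select each vertex independently with
probability $q=C\log|\aut(\mfX)|/n$. By \cite{annals},
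$|\aut(\mfX)|\le\exp(4\sqrt n\log^2n)$, so $q\le1/2$. Each automorphism
$g\ne1$ has at least $\eps_*n/3$ disjoint pairs $\{x,gx\}$ with $x\neq gx$.
So it preserves the selected set with probability at most
$\exp(-q\eps_*n/3)$. Take $C$ large and apply the union bound and Markov's
inequality.
\end{proof}

\subsection{Structure of the paper}
Section~\ref{sec:history} reviews earlier work. Section~\ref{sec:defs}
fixes notation and proves three algebraic lemmas. One of them
(Lemma~\ref{lem:product}) says that any automorphism defines a Laplacian
whose eigenvalues are subadditive under multiplication of functions.

The proof of Theorem~\ref{thm:main} passes from approximate to exact
statements. In Sec.~\ref{sec:embedding} we represent the vertices by unit
vectors so that almost all moved vertices are displaced by almost the same
distance. In Sec.~\ref{sec:dominant} we deduce that almost all
displacements have one color, and that short distances are nearly
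integral. Rounding them, we show in Sections~\ref{sec:local}
and~\ref{sec:global} that the graph of this color is a Cartesian power of a
Johnson graph. Section~\ref{sec:rest} treats the other colors. Open
problems are listed in Sec.~\ref{sec:open}.

\section{A brief history of the problem}\label{sec:history}

Linear lower bounds on the minimal degree go back to Bochert's work on
doubly transitive groups~\cite{bochert}. For PCCs of rank at least $3$,
Babai's 1981 paper~\cite{annals} gives motion at least $(\sqrt n-1)/2$; see
\cite[Sec.~15]{tucker}. Sun and Wilmes~\cite{sunwilmes} later classified
the PCCs with more than $\exp(Cn^{1/3}\log^{7/3}n)$ automorphisms.

Linear motion was proved by Babai for strongly regular
graphs~\cite{srg}, and by Kivva for rank $4$~\cite{kivva4} and for
distance-regular graphs of bounded diameter~\cite{kivva1,kivva2}, in each
case with explicit exceptions. For distance-regular graphs of arbitrary
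diameter, Pyber and Skresanov~\cite{PS} obtained $\Omega(n/\log^6n)$.
Eberhard's counterexamples~\cite{eberhard} include one family of rank $28$
and motion $2n^{7/8}$. Eberhard and Muzychuk~\cite{EM} showed that primitive
fusions of tensor powers of Johnson schemes are sandwiches when $m$ is
large in terms of $k$ and $d$.

Several of our ingredients have precedents. Comparing the expansion of the
support of an automorphism with the number of common neighbors is Babai's
spectral method~\cite{srg}. Lemma~\ref{lem:avg} is a form of Higman's
method of computing characters from displacement counts. Recognizing
Johnson and Hamming graphs by root lattices goes back to Cameron, Goethals,
Seidel and Shult~\cite{CGSS}, and to Terwilliger and Neumaier (see
\cite{BCN}). Kivva~\cite{kivva2} made such a characterization tolerant of
an error in the eigenvalue. The counting in Lemma~\ref{lem:bipartite} is in
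the spirit of the characterizations of Hamming graphs by Egawa~\cite{egawa}
and Nomura~\cite{nomura}.

\section{Definitions, notation: configurations and embeddings}
\label{sec:defs}

\begin{definition}[PCC]
A \emph{homogeneous coherent configuration} $\mfX=(\Omega,c)$ is a coloring
$c$ of $\Omega\times\Omega$ with the following properties. The diagonal is
one color class, denoted $0$. The color $i=c(x,y)$ determines
$i^*=c(y,x)$. The number of $z$ with $c(x,z)=i$ and $c(z,y)=j$ depends only
on $i$, $j$ and $c(x,y)$. It is \emph{primitive} if every other color class
is a connected digraph.
\end{definition}

\begin{definition}[Cameron sandwich]\label{def:sandwich}
Take $d$ disjoint $m$-sets, called \emph{factors}, whose elements are
called \emph{atoms}. The vertices of the \emph{Cameron graph}
$\calC(m,k,d)$ are the sets with $k$ atoms in each factor. Two of them are
adjacent if they differ by exchanging one atom. A coherent configuration on
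these vertices is a \emph{Cameron sandwich} if $W=S_m^d$ acts by
automorphisms and $c(x,z)$ determines the multiset of the $d$ sizes of
$x\setminus z$ within the factors.
\end{definition}

Let $\mfX$ be a PCC and $n=|\Omega|$. Write $z\sim_ix$ if $c(x,z)=i$, and
let $k_i$ be the number of such $z$. The real matrices that are constant on
color classes form the \emph{adjacency algebra} $\calA$. It is closed under
transposition and under ordinary and entrywise products, and it contains
the spectral projections of its symmetric members.

For functions from $\Omega$ to a Euclidean space put
$\la F,F'\ra=\E_x\la F_x,F'_x\ra$. Let $Q_i\in\calA$ average over the
$z\sim_ix$, and let $L_i=I-(Q_i+Q_{i^*})/2$. Thus $\la F,L_iF\ra$ is half
the mean of $|F_x-F_z|^2$ over the pairs of color $i$. For a distribution
$\nu$ on colors, put $L_\nu=\E_{i\sim\nu}L_i$.

\begin{definition}[Embedding]
An \emph{embedding} is a family $v=(v_x)_{x\in\Omega}$ of unit vectors with
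sum zero whose Gram matrix lies in $\calA$. We put
$\psi(i)=\la v,L_iv\ra$, so $|v_x-v_z|^2=2\psi(c(x,z))$.
\end{definition}

By primitivity an embedding is injective, so $\psi(i)>0$ for $i\ne0$. Each
nonzero orthogonal projection in $\calA$ that kills the constants is a
multiple of the Gram matrix of an embedding.

\begin{obs}\label{obs:basic}
\textup{(a)} If $y\sim_ix$ and $z\sim_jx$ are chosen independently, the law
of $c(y,z)$ is unchanged by conditioning on $(x,y)$, or on $(x,z)$.

\textup{(b)} If the pairs of color $i$ are joined by walks of $s$ steps of
color $r$, then $L_i\le s^2L_r$.

\textup{(c)} Let $F$ be nonconstant and $F^\circ=F-\E F$. There is an
embedding $v^F$ with
$\la v^F,Bv^F\ra=\la F^\circ,BF^\circ\ra/\|F^\circ\|^2$ for all
$B\in\calA$.
\end{obs}

\begin{proof}
Part (a) is coherence. For (b), each step of a random such walk is a
uniformly random pair of color $r$. For (c), project the Gram matrix of
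$F^\circ$ orthogonally onto $\calA$ and normalize. The result is positive
semidefinite, as one sees by pairing it with its own negative spectral
projection.
\end{proof}

Now let $G=\la g\ra\le\aut(\mfX)$ have prime order $p$ and support $S$. Put
$\eps=|S|/n$ and $\eps_0=(1-1/p)\eps$. A \emph{moved pair} is a uniformly
random $(x,h)\in S\times(G\setminus\{1\})$. Let $\pi$ be the law of
$c(x,hx)$; it is invariant under $i\mapsto i^*$. Put $L=L_\pi$. Let $\Pi$
subtract from a function its average over each $G$-orbit. It commutes with
$\calA$.

\begin{lemma}[Averaging]\label{lem:avg}
For $B\in\calA$ we have $\tr(\Pi B)=\eps_0\tr(LB)$, and $L$ is central in
$\calA$. If the Gram matrix of $F$ lies in $\calA$, then
$\la\Pi F,BF\ra=\eps_0\la LF,BF\ra$.
\end{lemma}

\begin{proof}
Both sides of the first identity equal $n\eps_0(B(0)-\E_{j\sim\pi}B(j))$.
Since $\Pi$ commutes with $\calA$, we get $\tr(LBB')=\tr(LB'B)$ for all
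$B,B'\in\calA$, so $L$ is central. The last assertion is the first one
applied to $B$ times the Gram matrix.
\end{proof}

Say that a function has \emph{frequency at most $a$} if it lies in the span
of the eigenspaces of $L$ with eigenvalues at most $a$.

\begin{lemma}[Products]\label{lem:product}
The product of real functions of frequencies at most $a$ and at most $b$
has frequency at most $a+b$.
\end{lemma}

\begin{proof}
Let $E_1,E_2,E_3$ be spectral projections of $L$ with eigenvalues
$\lambda_1,\lambda_2,\lambda_3$. Let
$t=\sum_xE_1\delta_x\otimes E_2\delta_x\otimes E_3\delta_x$. We must show
that $t\ne0$ implies $\lambda_3\le\lambda_1+\lambda_2$. Let $\Pi_s$ be $\Pi$
acting on the $s$-th tensor factor. By Lemma~\ref{lem:avg},
\[|\Pi_3t|^2=\tr\bigl(\Pi E_3(E_1\circ E_2)\bigr)=\eps_0\lambda_3|t|^2,\]
and likewise for $s=1,2$. As $t$ is $G$-invariant,
$(I-\Pi_1)(I-\Pi_2)\Pi_3t=0$. Hence $\Pi_3t$ is the orthogonal sum of
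$\Pi_1\Pi_3t$ and $(I-\Pi_1)\Pi_2\Pi_3t$, so
$|\Pi_3t|^2\le|\Pi_1t|^2+|\Pi_2t|^2$.
\end{proof}

The group $G$ acts orthogonally on the span of an embedding $v$. Let $P$ be
the projection onto the orthogonal complement of its fixed space. The
\emph{displacements} of $v$ are
\[u_x=Pv_x=(\Pi v)_x,\qquad \ell_x=|u_x|,\qquad u^h_x=v_x-v_{hx}.\]
They vanish off $S$, and $\ell>0$ on $S$. A hat denotes normalization to
unit length. We have
\begin{equation}\label{eq:orbit}
u=\E_{h\in G}\,u^h,\qquad
\ell_x^2=\E_{h\in G}\,\psi(c(x,hx)),\qquad
\psi(c(x,hx))\le2\ell_x^2 .
\end{equation}

A \emph{quadratic field} is a sum of matrix-valued functions
\[x\mapsto\sum_aB(x,a)\,(B_1v)_a(B_2v)_a^T,\qquad B,B_1,B_2\in\calA.\]
We use the Hilbert--Schmidt norm on matrices and write
$\overline T=\E_{h\in G}\,hTh^{-1}$.

\begin{lemma}[Quadratic fields]\label{lem:quad}
Suppose $Lv=\lambda v$ and put $\tau=\eps_0\lambda$. Let $M$ be a quadratic
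field with symmetric values. Then $\la v_x-v_y,M_x(v_x-v_y)\ra$ depends only
on $c(x,y)$. Moreover $\|PM\|^2=\tau\|M\|^2$ and
\begin{equation}\label{eq:third}
\eps_0\la M,LM\ra=2\tau\|M\|^2-\|PMP\|^2-\|\overline{PMP}\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Expanding shows that $\la v_y,M_xv_y\ra$, $\la v_x,M_xv_y\ra$ and
$\tr(M_xM_y)$ are the $(x,y)$-entries of ordinary and entrywise products of
members of $\calA$. In the same way,
$\sum_xM_x^2=\sum_{a,b}B(a,b)v_av_b^T$ for some $B\in\calA$. So
$\|PM\|^2=\la\Pi v,Bv\ra=\tau\la v,Bv\ra=\tau\|M\|^2$. Since
$M_{hx}=hM_xh^{-1}$, Lemma~\ref{lem:avg} shows that the left side of
\eqref{eq:third} is $\|M\|^2-\|\overline M\|^2$. Now split $M$ into four
blocks by $P$. Averaging kills the off-diagonal blocks and fixes
$(I-P)M(I-P)$.
\end{proof}

\begin{convention}
From now on we consider a sequence of PCCs with groups $G$ as above such
that $\eps\to0$. Asymptotic notation refers to this sequence, and we pass to
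subsequences freely. We shall prove that its members are eventually Cameron
sandwiches. This implies Theorem~\ref{thm:main}, since every non-identity
automorphism has a power of prime order.
\end{convention}

\section{An embedding with uniform displacement}\label{sec:embedding}

\begin{prop}\label{prop:uniform}
There is an embedding $v$ with $Lv=\lambda v$ for which the following hold.
Put $\tau=\eps_0\lambda=\|u\|^2$, $H^2=\tau/\eps$ and $f=\ell^2/H^2$.
\begin{itemize}
\item[(i)] $\E_{x\in S}|f_x-1|^q\to0$ for every fixed $q\ge1$.
\item[(ii)] Under $\pi$, the ratio $\psi/\lambda$ is uniformly integrable,
and $\pi(\psi\le\theta\lambda)\to0$ whenever $\theta\to0$.
\item[(iii)] $\|Lf-\lambda f\|^2=o(\lambda^2\eps)$.
\end{itemize}
\end{prop}

Note that $\lambda/2\le H^2\le\lambda$. The proof occupies this section.

\step{Step 0: choice of $v$.}
Let $A\to\infty$ and $\delta\to0$, with $\delta$ as small as needed in terms
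of $A$. Let both vary so slowly that $\eps$ is as small as needed in terms
of $A$ and $\delta$. Over all embeddings and all $b>0$, minimize
\[\E_\pi\bigl[\log\psi+(A/\delta)\log(\psi+b)\bigr]-(A/\delta-A)\log b .\]
The Gram matrices of embeddings form a compact convex set on which
$\psi>0$, so the minimum exists. For fixed $b$ the expression is concave in
the Gram matrix. As $L$ is central, each Gram matrix is a convex combination
of Gram matrices lying in single eigenspaces of $L$. So we may choose a
minimizer with $Lv=\lambda v$, where $\lambda=\E_\pi\psi$. Differentiating in
$b$ gives
\begin{equation}\label{eq:b}
\E_\pi[\psi/(\psi+b)]=\delta,\qquad\text{so}\qquad
\rho:=\lambda/(\delta b)\ge1 .
\end{equation}

In this section a \emph{random pair} $(x,z)$ is a uniform pair of color
$j\sim\pi$. We write $\Delta F=F_x-F_z$ and $w=\Delta v$. For weights
$\tilde\omega\geq0$ on the colors, put
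\[\calE_{\tilde\omega}(F,F')=\tfrac12\E\bigl[\tilde\omega(j)
\la\Delta F,\Delta F'\ra\bigr],\qquad
\calE_{\tilde\omega}(F)=\calE_{\tilde\omega}(F,F).\]
We use the weights $1$, $1/\psi$ and
$\omega=1/\psi+(A/\delta)/(\psi+b)$, with forms $\calE$, $\calE'$ and
$\calE_\omega$. Thus $\omega\le1/\psi+A\rho/\lambda$ and
$\E_\pi[\omega\psi]=A+1$. Differentiating in the direction of $v^F$ gives
\begin{equation}\label{eq:gap}
\calE_\omega(F)\ge(A+1)\Var F\qquad\text{for all }F.
\end{equation}
Equality holds for $v$. Hence $v$, and therefore $u$, is an eigenfunction of
$\E_\pi[\omega(j)L_j]$ with eigenvalue $A+1$. By Lemma~\ref{lem:avg},
$\la u,L_ju\ra=\tau\psi(j)$ for every $j$, so $\calE'(u)=\tau$.

\step{Step 1: basic estimates.}
Put $a=|\Delta u|^2-(\Delta\ell)^2\ge0$. Since $(\E\ell)^2\le\eps\tau$,
inequality \eqref{eq:gap} applied to $\ell$ gives
\begin{equation}\label{eq:angular}
\tfrac12\E[\omega a]\le(A+1)\eps\tau=o(\tau).
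\end{equation}
In particular $\calE'(\ell)=\tau-o(\tau)$. Let $\phi$ be nondecreasing with
$0\le\phi(t)\le t$. Then
$\la\Delta u,\Delta(\phi(\ell)\hat u)\ra-\Delta\ell\,\Delta\phi(\ell)$ lies
in $[0,a]$. Testing the two eigenvalue equations of $u$ against
$\phi(\ell)\hat u$, we obtain
\begin{equation}\label{eq:test}
\begin{gathered}
\calE(\ell,\phi(\ell))\le\lambda\,\E[\ell\phi(\ell)],\\
0\le(A+1)\E[\ell\phi(\ell)]-\calE_\omega(\ell,\phi(\ell))\le(A+1)\eps\tau .
\end{gathered}
\end{equation}

Let $\Sigma^j_x=\E_{z\sim_jx}\,\hat w\hat w^T$ and
$\Sigma=\E_{j\sim\pi}\Sigma^j$. These are quadratic fields. The numbers
$\kappa(r,j)=\tr(\Sigma^r_x\Sigma^j_x)$ are independent of $x$ and form a
positive semidefinite matrix with nonnegative entries. If $c(x,hx)=r$, then
$\kappa(r,j)=\la\hat u^h_x,\Sigma^j_x\hat u^h_x\ra$. As $\hat u_x^h$ lies in
the range of $P$,
\begin{equation}\label{eq:row}
\E_{r\sim\pi}\kappa(r,j)\le\eps^{-1}\E_x\tr(P\Sigma^j_x)
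=\tau/\eps\le\lambda\qquad\text{for every }j\neq0 .
\end{equation}
By \eqref{eq:orbit} and Cauchy--Schwarz, for $x\in S$ and every vector $y$,
\begin{equation}\label{eq:half}
\la\hat u_x,y\ra^2\le2\,\E_{h\ne1}\la\hat u^h_x,y\ra^2 .
\end{equation}
Put $e_x=\la\hat u_x,\Sigma_x\hat u_x\ra$ on $S$, and $e=0$ elsewhere. By
\eqref{eq:row}, \eqref{eq:half} and the symmetry of $\kappa$, we have
$e\le2\lambda$ everywhere. If $\ell_x>\ell_z$ then
$\Delta\ell\le\la\hat u_x,w\ra$. Therefore $\E e\ge\calE'(\ell)/2$, and for
all $\Theta\ge0$,
\begin{equation}\label{eq:radial}
\tfrac12\E\bigl[\tilde\omega(\Delta\ell)^2\,
\Theta(\max(\ell_x,\ell_z))\bigr]
\le4\lambda\max(\tilde\omega\psi)\,\E[1_S\Theta(\ell)] .
\end{equation}

\step{Step 2: $A(\rho-1)=o(1)$.}
It suffices to show that $\rho\to1$ as $\delta\to0$ with $A$ fixed and
$\eps$ negligible. Within this step $o(1)$ has that meaning. Let
$\Lambda=\log(1/\delta)$. By pigeonhole, choose
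$t\in[\delta^{3/4}b,\delta^{1/4}b]$ with
$\E_\pi[\psi;\,t<\psi\le\Lambda t]=o(\lambda)$. Put
$\sigma=\E_\pi[\psi;\,\psi\le t]/\lambda$ and $s^2=t\sqrt\Lambda$. By
\eqref{eq:orbit},
\[\E[\ell\min(\ell,s)]\le\E[\ell^2;\,\ell^2\le\Lambda t/2]+o(\tau)
\le(\sigma+o(1))\tau .\]
So \eqref{eq:test} gives
$\calE_\omega(\ell,\min(\ell,s))\le((A+1)\sigma+o(1))\tau$.

For a lower bound, keep only the colors with $\psi\le t$. By \eqref{eq:b}
they have $\pi$-measure $1-o(1)$. By \eqref{eq:angular}, they contribute
$(1+(1-o(1))A\rho\sigma-o(1))\tau$ to $\calE_\omega(\ell)$. We must discard
the pairs with $\max(\ell_x,\ell_z)>s$. If $\ell_x>s$, then by
\eqref{eq:orbit} at least a third of the $h\in G$ have
$\psi(c(x,hx))\ge s^2/2$. So \eqref{eq:b} gives
$\Pr[\ell>s]\le3\eps_0\delta(1+2b/s^2)$. By \eqref{eq:radial}, we discard at
most
\[12\tau(\delta+At/b)(1+2b/s^2)=o(\tau).\]
Thus $1+(1-o(1))A\rho\sigma\le(A+1)\sigma+o(1)$. Since $\sigma\le1\le\rho$,
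this forces $\sigma\to1$ and $\rho\to1$.

We shall use two consequences. First, by \eqref{eq:test},
\begin{equation}\label{eq:lower}
\calE'(\ell,\phi(\ell))\ge(1-o(1))\E[\ell\phi(\ell)]-(A+1)\eps\tau .
\end{equation}
Second, let $F^\flat$ be the component of $F$ of frequency at most
$(1-A^{-1/2})\lambda$. Apply \eqref{eq:gap} to $F^\flat$, using
$A\rho\le A+1$ and the centrality of $L$. We get
\begin{equation}\label{eq:flat}
\|F^\flat\|^2\le A^{-1/2}\calE'(F)+\eps\|F\|^2
\qquad\text{if $F$ vanishes off $S$.}
\end{equation}

\step{Step 3: $\E_{x\in S}\,\ell_x^q=O(\lambda^{q/2})$ for every fixed $q$.}
Apply \eqref{eq:gap} to powers of $\ell$ and bound the left side by
\eqref{eq:radial}. Induction gives the claim with a constant depending on
$\delta$. To remove this dependence, use \eqref{eq:lower} with
$\phi(t)=(t-s)_+$ and \eqref{eq:radial}. For all $s>0$ this gives
\[\Pr_S[\ell>2s]\le(3\lambda/s^2)\bigl(\Pr_S[\ell>s]+A\eps\bigr).\]
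Iterating, $\Pr_S[\ell>s\sqrt\lambda]=O_q(s^{-q}+A\eps)$ for $s\ge1$. Since
$\eps$ is negligible in terms of $A$ and $\delta$, the two bounds together
give the claim. In particular $\psi/\lambda$ is uniformly integrable, by
\eqref{eq:orbit}.

\step{Step 4: few displacements are short.}
Fix a small $\theta>0$ and let $J$ be the set of colors with
$\psi\le\theta\lambda$. Regard $\kappa$ as a bilinear form on $L^2(\pi)$. By
\eqref{eq:row}, $\kappa(1,1)\le\lambda$. The colors in $J$ contribute
$\tau\pi(J)-o(\tau)$ to $\calE'(\ell)$. So \eqref{eq:half} gives
$\kappa(1,1_J)\ge\lambda(\pi(J)-o(1))/8$.

Put $s=\theta^{1/4}\sqrt\lambda$ and write
\[\kappa(1_J,1_J)=\E\bigl[1_J(c(x,hx))\,1_J(j)\,
\la\hat u_x^h,\hat w\ra^2\bigr],\]
where $(x,h)$ is a moved pair, $j\sim\pi$ and $z\sim_jx$. Decompose $u_x$
according to the nontrivial characters $\chi$ of $G$. Then
$|u^h_x|^2=\sum_\chi|u_{x,\chi}|^2|1-\chi(h)|^2$, and $|1-\chi(h)|\le t$ for
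only an $O(t)$ fraction of the $h\ne1$. Hence, if $\ell_x>s$, only an
$O(\theta^{1/4})$ fraction of the $h\neq1$ have $c(x,hx)\in J$. By
\eqref{eq:row}, such $x$ contribute $O(\theta^{1/4}\lambda)$.

If $\ell_x\le s$ and $j\in J$, then $\ell_z\le3s$. By \eqref{eq:angular} and
\eqref{eq:lower}, these $x$ contribute at most $\eps^{-1}$ times
\[\calE'(\ell,\min(\ell,3s))+o(\tau)\le\E[\ell\min(\ell,3s)]+o(\tau)
\le3s\sqrt{\eps\tau}+o(\tau).\]
So $\kappa(1_J,1_J)=O(\theta^{1/4}\lambda)+o(\lambda)$. Cauchy--Schwarz for
$\kappa$ now gives $\pi(J)=O(\theta^{1/8})+o(1)$. This proves (ii).

\step{Step 5: $e$ is nearly constant on $S$.}
Let $\theta\to0$ slowly, and call $x$ \emph{low} if
$\ell_x<\theta\sqrt\lambda$. Only $o(|S|)$ vertices of $S$ are low. If $x$ is
not low, then
\[Pw=\Delta\ell\cdot\hat u_x+\ell_z(\hat u_x-\hat u_z),\]
and the last term has squared length at most $a\ell_z/\ell_x$. By
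\eqref{eq:angular} and \eqref{eq:radial}, the pairs with
$\max(\ell_x,\ell_z)>\sqrt\lambda/\theta$ contribute $o(\tau)$ to
$\calE'(u)$. On the others, $\ell_z/\ell_x\le\theta^{-2}$. So
\eqref{eq:angular} gives
\begin{equation}\label{eq:parallel}
\E\bigl[1_{x\text{ not low}}\,|Pw-\Delta\ell\cdot\hat u_x|^2/|w|^2\bigr]
=o(\tau).
\end{equation}
We have $\la\hat u^h_x,\hat u_x\ra^2=|u^h_x|^2/(4\ell_x^2)$, whose mean over
$h\ne1$ is $p'=p/(2(p-1))$. The low vertices are negligible by
\eqref{eq:row}. Hence
\begin{equation}\label{eq:norm}
\|\Sigma\|^2=\E_{(x,h)}\la\hat u^h_x,\Sigma_x\hat u^h_x\ra
=p'\,\E_Se+o(\lambda).
\end{equation}

Next we show that $\|\Sigma^\flat\|^2=o(\lambda)$. Let
$T^h=\hat u^h(\hat u^h)^T$ on $S$, and $T^h=0$ elsewhere. Since
$\Sigma^\flat$ is a quadratic field, Lemma~\ref{lem:quad} gives
\[\|\Sigma^\flat\|^2=\la\Sigma,\Sigma^\flat\ra
=\eps^{-1}\E_{h\ne1}\la T^h,P\Sigma^\flat P\ra
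\le\eps^{-1}\E_{h\ne1}\|(T^h)^\flat\|\,\sqrt\tau\,\|\Sigma^\flat\| .\]
By (ii), $T^h$ differs from $u^h(u^h)^T/\max(|u^h|^2,\theta\lambda)$ by
$o(\sqrt\eps)$ in norm, on average over $h$. The latter is a Lipschitz
function of $u$ with $\calE'$-energy $O(\eps/\theta)$. So \eqref{eq:flat}
gives $\E_h\|(T^h)^\flat\|=o(\sqrt\eps)$, and the claim follows.

Therefore $\eps_0\la\Sigma,L\Sigma\ra\ge\tau\|\Sigma\|^2-o(\tau\lambda)$. By
\eqref{eq:third} and \eqref{eq:norm},
\[\|P\Sigma P\|^2+\|\overline{P\Sigma P}\|^2
\le\tau p'\,\E_Se+o(\tau\lambda).\]
On the other hand, $|P\Sigma_xP|\ge e_x$. The orbit of $u_x$ spans a
$G$-invariant space of dimension at most $p-1$, on which
$\overline{P\Sigma_xP}$ has trace at least $e_x$. So the left side is at
least $(1+1/(p-1))\E e^2=2p'\eps\,\E_Se^2$. We conclude that
\[\E_Se^2\le(H^2/2)\,\E_Se+o(\lambda^2).\]
But $\E_Se\ge H^2/2-o(\lambda)$ by Step 1. Hence
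$\E_S(e-H^2/2)^2=o(\lambda^2)$.

\step{Step 6: conclusion.}
By Step 5 and \eqref{eq:parallel}, the pairs with $x$ not low contribute
$\tau/2+o(\tau)$ to $\calE'(\ell)=\tau-o(\tau)$. The pairs with both ends low
contribute $o(\tau)$, by \eqref{eq:radial}. By symmetry, it follows that the
pairs with neither end low also contribute $o(\tau)$. So only the pairs with
exactly one low end matter, and
\[\calE'(\ell,(\ell-H)_+)\le2\,\E[e\,(1-H/\ell)_+]+o(\tau)
=H^2\,\E[(1-H/\ell)_+]+o(\tau).\]
Comparison with \eqref{eq:lower} gives
$\E[(\ell^2-H^2)(1-H/\ell)_+]=o(\tau)$. The integrand is nonnegative and
$\E_S\ell^2=H^2$. With Step 3, this proves (i).

Finally, $\calE(\ell)\le\lambda\tau$, and $\|\ell^\flat\|^2=o(\tau)$ by
\eqref{eq:flat}. So, up to a relative error $o(1)$, the function $\ell$ lies
in the eigenspaces of $L$ with eigenvalues $(1+o(1))\lambda$. By (i) the same
holds for $f$. By Lemma~\ref{lem:product}, $f$ has frequency at most
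$2\lambda$. This proves (iii). \hfill$\Box$

\section{The dominant color}\label{sec:dominant}

Let $\calW$ be the sum of the eigenspaces of $L$ with eigenvalues in
$[(1-\eta)\lambda,(1+\eta)\lambda]$, where $\eta\to0$ slowly. Both $f$ and
$1_S$ lie within $o(\sqrt\eps)$ of $\calW$. Choose $S_0\subseteq S$ with
$|S_0|=(1-o(1))|S|$ on which $f\to1$ uniformly. An \emph{exit} is a pair
$(x,z)$ with $x\in S_0$ and $z\notin S$.

\begin{lemma}[Exits]\label{lem:exit}
Let $\nu$ be a distribution on colors, invariant under $i\mapsto i^*$, with
$L_\nu\le O(1)L$. Let $(x,z)$ be a uniform pair of color $i\sim\nu$, and let
$V_\nu(x)$ be the mean of $(f_x-f_z)^2$ given $x$.
\begin{itemize}
\item[(a)] If $0\le t\le1$ and $\E t=o(\eps)$, then
$\E[tV_\nu]=o(\lambda\eps)$.
\item[(b)] $\E[1_{x,z\in S}\,(f_x-f_z)^2]=o(\lambda\eps)$.
\end{itemize}
Consequently $\la f,L_\nu f\ra=\Pr[\mathrm{exit}]+o(\lambda\eps)$. The error
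terms depend on $\nu$ only through the implied constant.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:product}, $f$ and $f^2$ have frequency at most $4\lambda$.
Since $L$ is central, $L_\nu$ has norm $O(\lambda)$ on such functions. We
have
\begin{equation}\label{eq:V}
V_\nu=2fL_\nu f-L_\nu(f^2),
\end{equation}
so (a) follows from Cauchy--Schwarz and Prop.~\ref{prop:uniform}(i). By (a),
it suffices to prove (b) for $x,z\in S_0$. There
$|\Delta f|\le2|\Delta(f^2-f)|$, and
$\la f^2-f,L_\nu(f^2-f)\ra=O(\lambda)\|f^2-f\|^2=o(\lambda\eps)$.
\end{proof}

\begin{lemma}[Dominant color]\label{lem:dominant}
There is a color $r=r^*$ with $\pi(r)\to1$. All eigenvalues of $L_r$ on
$\calW$ are $(1+o(1))\lambda$.
\end{lemma}

\begin{proof}
Take a moved pair $(x,h)$, an independent color $j\sim\pi$, and $z\sim_jx$.
Put $y=hx$, $i=c(x,y)$ and $q=\la v_x-v_y,v_x-v_z\ra$. By
Lemma~\ref{lem:exit}, $(x,z)$ is an exit with probability
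$(1+o(1))\lambda$. So the exits account for all but $o(\lambda\tau)$ of
$\la u,Lu\ra=\lambda\tau$. Consequently
$\E[1_{z\in S}|u_x-u_z|^2]=o(\lambda^2)$.

If $z\notin S$, then $c(y,z)=j$ and $q=\psi(i)$. If $z\in S$, we use
$|q|\le\sqrt{2\psi(i)}\,|u_x-u_z|$. Let $\theta\to0$ slowly. Then, except
with probability $o(\lambda)$,
\[|q|\ge\theta\lambda\ \text{ and }\ \psi(i)\le\lambda/\theta
\quad\Longrightarrow\quad c(y,z)=j .\]
By Obs.~\ref{obs:basic}(a), the law of the colors on the triangle $xyz$ is
symmetric in $y$ and $z$. So, except with probability $o(\lambda)$, the
conditions $|q|\ge\theta\lambda$ and $\psi(j)\le\lambda/\theta$ imply
$c(z,y)=i$.

Given $j$, an exit has probability $O(\psi(j))$, because
$\la u,L_ju\ra=\tau\psi(j)$. By Prop.~\ref{prop:uniform}(ii) and
Lemma~\ref{lem:exit}(a), almost all exits therefore satisfy
$\psi(i)\ge\theta\lambda$ and $\psi(j)\le\lambda/\theta$. Hence they have
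$j^*=i$. Replacing $h$ by $h^{-1}$, we see that
\begin{equation}\label{eq:same}
\text{exits that violate $i=j=j^*$ have probability $o(\lambda)$.}
\end{equation}

For $r=r^*$, let $X(r)$ be the probability, given $j=r$, of an exit with
$i=r$. Put $X(r)=0$ for other colors. Then $X\le(1+o(1))\psi$, and
$\E_\pi X=(1+o(1))\lambda$ by \eqref{eq:same}. Thus $X=(1+o(1))\psi$ on a set
$\calR$ of symmetric colors of $\pi$-measure $1-o(1)$.

Let $r\in\calR$ and let $\mu$ be an eigenvalue of $L_r$ on $\calW$. Take an
embedding in $\calW$ with this eigenvalue, and let $\tilde u^h$ be its
displacements. Then $L_r|\tilde u^h|\le\mu|\tilde u^h|$ pointwise. Average
this over the moved pairs. The edges inside $S$ cancel, and
$|\tilde u^h_x|=\sqrt{2\mu}$ when $c(x,hx)=r$. So
\[X(r)\sqrt{2\mu}\le\mu\,\E_{(x,h)}|\tilde u^h_x|
\le\mu\sqrt{2(1+\eta)\lambda}.\]
Since $\mu>0$, we get $L_r\ge(1-o(1))\psi(r)^2/\lambda$ on $\calW$. Applied
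to $v$, this gives $\psi(r)\le(1+o(1))\lambda$. As $\psi/\lambda$ is
uniformly integrable with mean $1$, we may shrink $\calR$ so that
$\psi=(1+o(1))\lambda$ on it. Then
\[L_r\ge(1-o(1))\lambda\quad\text{on $\calW$, for all $r\in\calR$.}\]

If no color had $\pi$-measure $1-o(1)$, we could choose
$\calR_1\subseteq\calR$ with $\pi(\calR_1)$ bounded away from $0$ and $1$.
Let $\nu$ be $\pi$ conditioned on $\calR_1$. Since $L\le(1+\eta)\lambda$ on
$\calW$, the last display forces $L_\nu=(1+o(1))\lambda$ on $\calW$. So
$\|L_\nu f-\lambda f\|=o(\lambda\sqrt\eps)$, and \eqref{eq:V} gives
$\E_S|V_\nu-\lambda|=o(\lambda)$. By Lemma~\ref{lem:exit}, a $\nu$-step from
almost any $x\in S$ is an exit with probability $(1+o(1))\lambda$. So exits
with $j\in\calR_1$ and $i\notin\calR_1$ have probability $\Omega(\lambda)$,
contrary to \eqref{eq:same}.

Thus $\pi(r)\to1$ for some $r\in\calR$. The upper bound on the eigenvalues
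follows from $\pi(r)L_r\le L$.
\end{proof}

Let $\Gamma$ be the graph of color $r$, and put $M=\lambda k_r$. From now on
adjacency refers to $\Gamma$ and is written $\sim$. Vertices are
\emph{nearby} if their distance in $\Gamma$ is bounded. The following
statements hold for every fixed bound, so we do not keep track of it.

We also \emph{replace $v$ by $v^f$}, and let $\psi$, $u$, $\ell$ refer to the
new embedding. We have $\|L_rf-\lambda f\|=o(\lambda\sqrt\eps)$, so
$\psi(r)=(1+o(1))\lambda$.

\begin{prop}[Integrality]\label{prop:integral}
For nearby $x,z$ there is an integer $\partial(x,z)$, depending only on
$c(x,z)$, with $\psi(c(x,z))=(\partial(x,z)+o(1))\lambda$. The following
hold, uniformly.
\begin{itemize}
\item[(D1)] Adjacent vertices have $(1+o(1))M$ common neighbors.
\item[(D2)] For nearby $x,z$, all but $o(M)$ neighbors $a$ of $x$ satisfy
$c(a,z)=c(x,z)$ or $\partial(a,z)=\partial(x,z)+1$.
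\item[(D3)] Let $i$ be the color of a nearby pair, $(x,h)$ a moved pair with
$c(x,hx)=r$, and $z\sim_ix$. With probability $1-o(\lambda)$, either $z$ is
fixed by $G$ or $|u^h_x-u^h_z|=o(\sqrt\lambda)$.
\item[(D4)] There is an edge $(x,y)$ with $y=hx$ such that all but $o(M)$
neighbors $z$ of $x$ satisfy the conclusion of \textup{(D3)}. Moreover $x$
and $y$ have a common neighbor $a$ such that all but $o(M)$ common neighbors
of $x$ and $a$ are adjacent to $y$.
\end{itemize}
\end{prop}

We call the edge in (D4) the \emph{good edge}.

\begin{proof}
Let $\nu$ be uniform on $\{i,i^*\}$. By Obs.~\ref{obs:basic}(b),
$L_\nu\le O(1)L$. Lemma~\ref{lem:avg} and Prop.~\ref{prop:uniform}(iii) give
\[\la u,L_\nu u\ra=\eps_0\la Lf,L_\nu f\ra/\Var f
=H^2\la f,L_\nu f\ra+o(\lambda\tau).\]
Since $\pi(r)\to1$, we have $\ell\ge(1-o(1))H$ on almost all of $S$. By
Lemma~\ref{lem:exit}, the exits alone account for the right side. Hence
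$\E[1_{x,z\in S}|u_x-u_z|^2]=o(\lambda\tau)$, and (D3) follows by Markov's
inequality.

Put $y=hx$. If $z$ is fixed, then $c(y,z)=c(x,z)$. If
$|u^h_x-u^h_z|=o(\sqrt\lambda)$ except on an event of probability
$o(\lambda)$, it is because $|u_x-u_z|=o(\sqrt\lambda)$ there. Then
$\la v_x-v_y,v_x-v_z\ra=o(\lambda)$, which means
$\psi(c(y,z))=\psi(i)+(1+o(1))\lambda$. Taking $i=r$ gives (D1), since exits
have probability $(1+o(1))\lambda$.

By Obs.~\ref{obs:basic}(a), the same alternative holds for every pair $(x,z)$
of color $i$ and all but $o(M)$ neighbors $y$ of $x$. Now let $x\sim x'$. By
(D1), some common neighbor satisfies the alternative for both $(x,z)$ and
$(x',z)$. So $\psi(c(x,z))$ and $\psi(c(x',z))$ differ by an integer multiple
of $\lambda$, up to $o(\lambda)$. Induction on the distance defines
$\partial$ and gives (D2).

Off $S$ we have $Q_rf=-L_rf$, so
$\|1_{\Omega\setminus S}Q_rf\|^2=o(\lambda^2\eps)$. Hence
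$Q_rf(a)=o(\lambda)$ for almost all exits $(x,a)$ of color $r$. Take a
typical such exit and a typical $h$. By Lemma~\ref{lem:exit}(a), $(x,h)$
satisfies the first part of (D4). By Lemma~\ref{lem:exit}(b), only $o(M)$
neighbors of $x$ in $S$ have $f<1/2$. Only $o(M)$ neighbors of $a$ have
$f\ge1/2$. So all but $o(M)$ common neighbors of $x$ and $a$ are fixed, and
therefore adjacent to $hx$.
\end{proof}

\section{The local structure of $\Gamma$}\label{sec:local}

For an edge $(x,y)$, let $\mu$ be the number of $z\sim x$ with
$\partial(y,z)=0$, and let $(m-2)\mu$ be the number with $\partial(y,z)=1$.
These numbers do not depend on the edge. By (D1) and (D2),
\[1\le\mu=o(M),\qquad m\mu=(1+o(1))M,\qquad m\to\infty .\]

\subsection{Labels and stars}

We use a theorem of Vijayakumar~\cite{vijay}: \emph{a symmetric matrix with
diagonal entries $2$ and other entries in $\{0,\pm1\}$ is positive
semidefinite if all its principal submatrices of order at most $10$ are.}
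Any absolute bound would suffice; see also \cite{JP}.

\begin{lemma}[Labels]\label{lem:labels}
The vertices $x$ of a ball of bounded radius can be labeled by sets $\bar x$
of ``atoms'' so that $\partial(x,y)=|D(x,y)|/2$, where
$D(x,y)=\bar x\mathbin\triangle\bar y$.
\end{lemma}

\begin{proof}
Work in a larger ball. For oriented edges $xx'$ and $yy'$, consider the
integer
$\partial(x,y')+\partial(x',y)-\partial(x,y)-\partial(x',y')$. Up to $o(1)$,
it equals $\la v_x-v_{x'},v_y-v_{y'}\ra/\lambda$. So these integers form a
matrix with diagonal $2$ whose principal submatrices of order at most $10$
are positive semidefinite. Rows with a common entry $\pm2$ agree up to sign,
and we may discard such duplicates. By Vijayakumar's theorem the whole matrix
is positive semidefinite.

Hence there are points $\tilde x$ with
$|\tilde x-\tilde y|^2=2\partial(x,y)$. The edges are roots of an integral
lattice, which is a sum of root lattices of types $A$, $D$, $E$
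\cite[Ch.~3]{BCN}. An inner edge has inner product $1$ with $m-2$ different
roots at the same vertex, so its component is not of type $E$. Thus, in
suitable orthonormal coordinates, every inner edge has the form
$\pm\mathbf e_\alpha\pm\mathbf e_\beta$.

Let $\tilde y-\tilde x=\mathbf e_\alpha+\mathbf e_\gamma$ be an inner edge,
after a choice of signs. We may assume that at least $(m-2)/2$ edge vectors
at $x$ have the form $\mathbf e_\alpha\pm\mathbf e_\beta$. For nearby $z$,
choose one of them that satisfies (D2) and has
$\tilde z_\beta=\tilde x_\beta$. This shows that
$\tilde z_\alpha-\tilde x_\alpha\in\{0,1\}$. By (D2), most of the endpoints
of these edges are adjacent to $y$. They give many edge vectors
$-\mathbf e_\gamma\pm\mathbf e_\beta$ at $y$, and the same argument applies
to $\gamma$. So each relevant coordinate takes just two values, differing by
$1$. These coordinates are the atoms.
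\end{proof}

In terms of labels, the second alternative in (D3) says that
$D(z,hz)=D(x,hx)$ and that $\bar z$ agrees with $\bar x$ on these two atoms.

Let $\calB_x$ be the graph on the atoms whose edges are the sets $D(x,y)$
with $y\sim x$. Each edge comes from exactly $\mu$ neighbors. Write
$N_x(\alpha)$ and $\deg_x\alpha$ for neighborhoods and degrees in $\calB_x$.
By the definition of $m$,
\begin{equation}\label{eq:degsum}
\deg_x\alpha+\deg_x\gamma=m\qquad\text{for every edge $\alpha\gamma$ of }
\calB_x .
\end{equation}
Call $\alpha$ \emph{heavy} at $x$ if $\deg_x\alpha\ge m/3$. Its \emph{star}
$\St(x,\alpha)$ consists of $x$ and the $y\sim x$ with $\alpha\in D(x,y)$.
All labels in the star differ from $\bar x\mathbin\triangle\{\alpha\}$ in one
atom. So, for nearby $o$, the function $\partial(\cdot,o)$ is constant on the
star, except at $O(\mu)$ vertices where it is smaller by $1$. The
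non-exceptional vertices are \emph{far} from $o$.

\begin{lemma}[Stars]\label{lem:star}
Let $\alpha$ be heavy at $x$.
\begin{itemize}
\item[(a)] $c(y,o)$ is the same for all $y\in\St(x,\alpha)$ that are far
from $o$.
\item[(b)] Vertices of the star with different labels are adjacent.
\item[(c)] If $y\sim x$ and $D(x,y)=\{\alpha,\gamma\}$, then the
transposition $(\alpha\,\gamma)$ maps $N_x(\alpha)$ onto $N_y(\gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
The star has $\Omega(M)$ vertices. By (D2) for the pair $(x,y)$, each $y$ in
it is adjacent to all but $o(M)$ of them. Let $y,y'$ be far from $o$. By
(D2) for $(y,o)$ and $(y',o)$, some far common neighbor $a$ has
$c(y,o)=c(a,o)=c(y',o)$. This is (a). Taking $o$ in the star and comparing
with $x$ gives (b). Part (b) gives one inclusion in (c), and exchanging $x$
and $y$ gives the other.
\end{proof}

\subsection{Transport along an edge}

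If $\partial(y,z)=2$, let $t(y,z)$ be the number of edges of $\calB_y$ inside
$D(y,z)$. Both $t(y,z)$ and the sum of $\deg_y$ over $D(y,z)$ are determined
by the numbers of neighbors $a$ of $y$ with $\partial(a,z)=1$ and
$\partial(a,z)=2$. So they depend only on $c(y,z)$.

\begin{lemma}\label{lem:twostep}
Let $y\sim x\sim z$ and $\partial(y,z)=2$. Then $t(y,z)\ge2$, and the sum of
$\deg_y$ over $D(y,z)$ is $2m$.
\end{lemma}

\begin{proof}
By coherence we may assume that $(x,y)$ is the good edge. One atom of
$D(x,z)$ is heavy, so by Lemma~\ref{lem:star}(a) there are $\Omega(M)$
choices of $z$ with the given color $c(y,z)$. None of them is fixed. By (D4),
one of them has $D(y,hz)=D(x,z)$. As $hz\sim y$, the set $D(y,z)$ is the
union of two disjoint edges of $\calB_y$. Now use \eqref{eq:degsum}.
\end{proof}

\begin{lemma}[Degrees]\label{lem:degrees}
If $x\sim y$ and $D(x,y)=\{\alpha,\gamma\}$, then the transposition
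$(\alpha\,\gamma)$ carries the degrees of $\calB_x$ to those of $\calB_y$.
\end{lemma}

\begin{proof}
Let $\alpha$ be heavy at $x$. For the atoms $\alpha,\gamma$ the claim follows
from Lemma~\ref{lem:star}(c) and \eqref{eq:degsum}. Put $s=\deg_y-\deg_x$,
and let $K$ be a component of
$(\calB_x\cup\calB_y)-\{\alpha,\gamma\}$. By Lemma~\ref{lem:twostep} and
\eqref{eq:degsum}, the values of $s$ at the ends of any edge of $K$ sum to
zero. So either $s=0$ on $K$, or $K$ is bipartite and $s=\pm s_0$ on its two
sides.

In the second case, sum $s$ over the two sides with opposite signs. The edges
inside $K$ cancel. So do the edges at $\alpha$ in $\calB_x$ and at $\gamma$
in $\calB_y$, by Lemma~\ref{lem:star}(c). If $\gamma$ is heavy at $x$, the
remaining edges cancel for the same reason. Otherwise
$|s_0||K|\le2(\deg_x\gamma-1)<2m/3-2$. If $s_0\ne0$, then $K$ meets
$N_x(\gamma)$ or $N_y(\alpha)$. So it contains an atom of degree greater than
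$2m/3$, and $|K|>2m/3-2$. Hence $s_0=0$.
\end{proof}

For an edge $(x,y)$, call an edge $D(x,z)$ of $\calB_x$ \emph{crowded} if
$\partial(y,z)=2$ and $t(y,z)\ge3$.

\begin{lemma}\label{lem:crowded}
One atom of the good edge has degree $o(m)$. Every edge of $\Gamma$ has
$o(m^2)$ crowded edges.
\end{lemma}

\begin{proof}
Take $x,y,a$ as in (D4). Write $D(x,y)=\{\alpha,\gamma\}$ and
$D(x,a)=\{\alpha,\gamma_1\}$. By (D2) and (D4), all but $o(M)$ of the
$z\sim x$ with $\gamma_1\in D(x,z)$ are adjacent to $a$, and hence all but
$o(M)$ of them are adjacent to $y$. But at most $2\mu$ of them have
$\partial(y,z)\le1$. So $\deg_x\gamma=\deg_x\gamma_1=o(m)$.

A crowded edge meets $N_y(\alpha)$ or $N_y(\gamma)$. The first set has $o(m)$
atoms, and the second consists of atoms of degree $o(m)$. So there are
$o(m^2)$ crowded edges. By coherence, their number is the same for all edges
of $\Gamma$.
\end{proof}

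\begin{lemma}\label{lem:bipartite}
There is $k=o(m)$ such that every nontrivial component of every $\calB_x$ is
the complete bipartite graph $K_{k,m-k}$. If $x\sim y$ and
$D(x,y)=\{\alpha,\gamma\}$, then $(\alpha\,\gamma)$ maps $\calB_x$ onto
$\calB_y$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $y\sim x$ with
$D(x,y)=\{\alpha,\gamma\}$. Let $\beta\notin\{\alpha,\gamma\}$, and suppose
$\alpha,\beta$ are heavy at $x$. Take
$\beta'\in N_y(\beta)\setminus\{\alpha,\gamma\}$ and $o\sim y$ with
$D(y,o)=\{\beta,\beta'\}$. Then take
$\gamma'\in N_o(\gamma)\setminus\{\alpha,\beta,\beta'\}$ and $o'\sim o$ with
$D(o,o')=\{\gamma,\gamma'\}$. By Lemma~\ref{lem:degrees}, $\beta$ is heavy at
$y$ and $\gamma$ is heavy at $o$. By Lemma~\ref{lem:star}(a), all these $o$
and $o'$ have the same color from $x$. Hence
\begin{equation}\label{eq:plane}
\text{all the sets $\{\alpha,\beta,\beta',\gamma\}$,
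$\{\alpha,\beta,\beta',\gamma'\}$ span equally many edges of $\calB_x$.}
\end{equation}

\step{No component of $\calB_x$ consists of heavy atoms only.}
Suppose one does. Call two of its atoms \emph{partners} if they have at least
two common neighbors. Let $\alpha,\beta$ be partners with common neighbors
$\gamma_1,\gamma_2$. Take $y,z\sim x$ with $D(x,y)=\{\alpha,\gamma_1\}$ and
$D(x,z)=\{\beta,\gamma_2\}$. By Lemma~\ref{lem:star}(c), $\calB_y$ contains
$\alpha\gamma_1$, $\gamma_1\gamma_2$ and $\alpha\beta$, so $t(y,z)\ge3$. By
Lemma~\ref{lem:star}(a), this holds for all $y\in\St(x,\alpha)$ and
$z\in\St(x,\beta)$ with $\partial(y,z)=2$. So, by Lemma~\ref{lem:crowded},
each atom has $o(m)$ partners.

Now fix an edge $\alpha\gamma$ of the component and a corresponding $y$. By
Lemma~\ref{lem:crowded} for $(y,x)$, the number in \eqref{eq:plane} exceeds
$2$ for only $o(m)$ atoms $\beta$. Choose
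$\beta\in N_x(\gamma)\setminus\{\alpha\}$ outside this set and not a partner
of $\alpha$. Then $\alpha\gamma$ and $\beta\gamma$ are the only edges in
$\{\alpha,\beta,\beta',\gamma\}$. So both edges in
$\{\alpha,\beta,\beta',\gamma'\}$ contain $\gamma'$. Since $\gamma'$ is not a
common neighbor of $\alpha$ and $\beta$, it is adjacent to $\beta'$ and to
one of $\alpha,\beta$. There are $\Omega(m)$ choices of $\gamma'$, so
$\beta'$ is a partner of $\alpha$ or of $\beta$. But there are $\Omega(m)$
choices of $\beta'$, a contradiction.

\step{The components are complete bipartite.}
By \eqref{eq:degsum}, each component is now bipartite with degrees
$d_1>2m/3$ and $d_2<m/3$. Let $\alpha,\beta$ be heavy atoms with a common
neighbor, and let $\phi(\gamma)$ be the number of neighbors of $\gamma$ in
$\{\alpha,\beta\}$. In \eqref{eq:plane} the atoms $\gamma,\beta',\gamma'$
have degree $d_2$ at $x$, by Lemma~\ref{lem:degrees}. So they are pairwise
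non-adjacent, and \eqref{eq:plane} says $\phi(\gamma')=\phi(\gamma)$.

Thus each value of $\phi$ on $N_x(\alpha)$ is taken by at least $d_1-3$
atoms. The value $2$ occurs, so
$|N_x(\alpha)\mathbin\triangle N_x(\beta)|\le6$. Therefore the value $1$ does
not occur, and $N_x(\alpha)=N_x(\beta)$.

\step{Transport.}
Let $D(x,y)=\{\alpha,\gamma\}$ with $\alpha$ heavy at $x$. We claim that each
$\beta\in N_x(\gamma)\setminus\{\alpha\}$ lies in $N_y(\alpha)$. Equivalently,
for every $z\sim x$ with $\partial(y,z)=1$, the vertex $y$ has a neighbor $a$
with $\partial(a,z)=0$. The existence of $a$ depends only on $c(y,z)$, so it
suffices to treat the good edge. There, by (D4), some edge $\beta\gamma'$ of
$\calB_x$ with $\gamma'\neq\gamma$ is also an edge of $\calB_y$. Since
$\gamma'\in N_y(\gamma)$, we get $N_y(\beta)=N_y(\gamma)\ni\alpha$, as
claimed.

So $(\alpha\,\gamma)$ maps the component of $\alpha\gamma$ in $\calB_x$ onto
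its component in $\calB_y$. An edge $D(x,z)$ of another component lies in
$\calB_y$ because $t(y,z)\ge2$. The two graphs have equally many edges, so
they correspond.

Finally, the number of crowded edges is now $(d_1-1)(d_2-1)$, and it is the
same for all edges of $\Gamma$. So $d_2$ is a constant $k$, and $k=o(m)$ by
Lemma~\ref{lem:crowded}.
\end{proof}

Let $d$ be the number of components. Then $k_r=\mu dk(m-k)$, so
$\lambda=(1+o(1))/(dk)$. The heavy atoms at $x$ form a vertex of
$\calC=\calC(m,k,d)$. It is determined by $\bar x$, and it moves along an
edge of $\calC$ when $x$ moves along an edge of $\Gamma$.

\subsection{Labels are distinct}

\begin{lemma}\label{lem:injective}
If $x,z$ are nearby and $\partial(x,z)=0$, then $x=z$.
\end{lemma}

\begin{proof}
Suppose such a pair has color $j\ne0$. Let $y\sim x$, let
$\alpha\in D(x,y)$ be heavy at $x$, and let $z\sim_jx$. Put $i=c(y,z)$. We
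claim that
\begin{equation}\label{eq:type}
c(x,a)=i\qquad\text{for all }a\in\St(z,\alpha)\setminus\{z\}.
\end{equation}
By Lemma~\ref{lem:star}(a) we may assume $\bar a\ne\bar y$. Then the same
lemma, applied at $z$ and at $x$, gives $c(y,z)=c(y,a)=c(x,a)$.

Choose $z\sim_jx$ and $a\sim z$ at random, and condition on $c(x,a)=i$. Then
$a$ is uniform among the $a\sim_ix$. The probability that $c(y,z)=i$ is the
same for all $y\sim x$. So, by \eqref{eq:type}, the atom of $D(x,a)$ that is
heavy at $x$ is uniform among the $dk=(1+o(1))/\lambda$ heavy atoms.

Now let $y=hx$, where $(x,h)$ is a moved pair with $c(x,hx)=r$. If
$\alpha\in D(x,a)$, the second alternative of (D3) fails for $a$. Hence,
given $c(y,z)=i$ and $\alpha\in D(x,a)$, the vertex $a$ is fixed with
probability $1-o(1)$, uniformly in $i$. In that case $z$ and $hz$ are
neighbors of $a$ with labels $\bar x$ and $\bar y$. They lie in a common star
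at $a$, so they are adjacent. Then \eqref{eq:type} gives $c(x,hz)=i$. To
summarize: for each $i$, given $c(y,z)=i$, with probability $1-o(1)$ the
quadrangle $x,y,hz,z$ has sides of colors $r,j,r,j$ and both diagonals of
color $i$. The same holds with $j^*$ in place of $j$.

We now pass to an embedding $v$ in $\calW$ that is an eigenfunction of $L_j$
with the \emph{least} eigenvalue on $\calW$. This eigenvalue is
$\psi(j)>0$, and $\psi(r)=(1+o(1))\lambda$ by Lemma~\ref{lem:dominant}. For a
quadrangle as above, $|u^h_x|=|u^h_z|$ and
\[|u^h_x-u^h_z|^2=4\bigl(\psi(r)+\psi(j)-\psi(i)\bigr)
=4\la v_x-v_y,v_x-v_z\ra .\]
So this inner product is nonnegative for every $i$ that occurs. Its mean over
$z$, averaged over $j$ and $j^*$, is $\la L_rv,L_jv\ra=\psi(r)\psi(j)$. Thus
these quadrangles contribute at least $(2-o(1))\eps\lambda\psi(j)$ to
\[\E_{h\ne1}\la u^h,L_ju^h\ra=\psi(j)\,\E_{h\ne1}\|u^h\|^2
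=(2+o(1))\eps\lambda\psi(j).\]
They contribute nothing to $\E_{h\neq1}\la|u^h|,L_j|u^h|\ra$, which is
therefore $o(\eps\lambda\psi(j))$.

But for most $h$, the function $|u^h|$ is within $o(\sqrt{\lambda\eps})$ of
$\sqrt{2\lambda}\,1_S$, and hence of $\calW$. Since $L_j$ preserves $\calW$
and is at least $\psi(j)$ there, the same quantity is at least
$(2-o(1))\eps\lambda\psi(j)$. This is a contradiction.
\end{proof}

\section{From local to global}\label{sec:global}

\begin{prop}\label{prop:graph}
$\Gamma\cong\calC(m,k,d)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:bipartite} and~\ref{lem:injective}, $\mu=1$ and every ball
of radius $4$ in $\Gamma$ is isomorphic to a ball of $\calC$. Call an
isomorphism from such a ball of $\calC$ onto one of $\Gamma$ a \emph{chart}.

The neighborhood of a vertex of $\calC$ is a disjoint union of $d$ grids
$K_k\,\square\,K_{m-k}$, and each of its automorphisms comes from
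$S_m\wr S_d$. A vertex at distance $s\ge2$ from the center is determined by
its neighbors at distance $s-1$. So every isomorphism between balls of radius
$1$ extends to a unique chart. Charts can therefore be continued along paths
of $\calC$, and continuation around a closed path of length at most $4$ is
trivial.

The graph $\calC$ is the basis graph of a matroid. By Maurer's
theorem~\cite{maurer}, all its closed paths can be contracted using triangles
and quadrangles. Since $\Gamma$ is connected, continuation yields a covering
$\varphi:\calC\to\Gamma$. By uniqueness of continuation, any two vertices in
a fiber are related by some $\sigma\in S_m\wr S_d$ with
$\varphi\sigma=\varphi$. We show that $\sigma=1$.

By Lemma~\ref{lem:dominant}, some embedding $v$ is an eigenfunction of the
Laplacian $k_rL_r$ of $\Gamma$ with eigenvalue $(1+o(1))M=(1+o(1))m$. The
Laplacian eigenvalues of $\calC$ are
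\begin{equation}\label{eq:spectrum}
\textstyle\sum_{s=1}^dq_s(m+1-q_s),\qquad0\le q_s\le k .
\end{equation}
The corresponding eigenfunctions are polynomials of degree $\sum q_s$ in the
indicators of the atoms. So our eigenvalue is $m$, and
$v_{\varphi(X)}=\sum_{\alpha\in X}\xi_\alpha$ for some vectors $\xi_\alpha$.
Hence $\xi_{\sigma\alpha}-\xi_{\sigma\beta}=\xi_\alpha-\xi_\beta$ whenever
$\alpha,\beta$ lie in the same factor.

If $\sigma$ moved a factor, then $v$ would agree at two different neighbors
of some vertex, contrary to injectivity. So $\sigma$ fixes each factor. Then
$\xi_{\sigma\alpha}-\xi_\alpha$ is constant on each factor and sums to zero
there. So it vanishes, and injectivity gives $\sigma\alpha=\alpha$.
\end{proof}

\section{The remaining colors}\label{sec:rest}

Identify $\Gamma$ with $\calC$. The color $c(x,z)$ determines $\dist(x,z)$.
Let $j_s$ be the size of $x\setminus z$ in factor $s$. The color also
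determines the number $\sum j_s^2$ of neighbors $y$ of $x$ that are closer to
$z$. Among these, exactly $t^2\cdot|\{s:j_s=t\}|$ lower this number by
$2t-1$. So the color determines the multiset of the $j_s$. It remains to show
that $W=S_m^d$ preserves the colors.

Call a distance $D$ \emph{flat} if $c(x,z)=c(y,z)$ whenever $\dist(x,z)=D$
and $y$ arises from $x$ by exchanging two atoms outside $z$. By
Lemma~\ref{lem:star}(a), all $D\le4$ are flat.

\begin{lemma}\label{lem:flat}
If $D$ and $D+1$ are flat, then $W$ preserves the colors of pairs at distance
$D$.
\end{lemma}

\begin{proof}
Applying flatness at both ends, we see that at these distances
$c(x,z)=F(x\cap z)$ for some function $F$. Let $K\cup\{\beta\}$ and
$K\cup\{\beta'\}$ be two intersections at distance $D$, with $\beta,\beta'$
in the same factor. Choose $x,z$ with $x\cap z=K$, $\beta\in z$ and
$\beta'\notin x\cup z$, and put $z'=z\setminus\{\beta\}\cup\{\beta'\}$. Then
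$c(x,z)=c(x,z')$.

So the multiset of colors $c(y,z)$, over the neighbors $y$ of $x$ closer to
$z$, equals the corresponding multiset for $z'$. The two differ only in that
copies of $F(K\cup\{\beta\})$ are replaced by $F(K\cup\{\beta'\})$. Hence
these colors are equal. So $F$ depends only on the sizes of its argument in
the factors.
\end{proof}

\begin{lemma}\label{lem:marginal}
Let $B\in\calA$, and let $\phi,\phi'$ be polynomials of degree at most $3$ in
the indicators of the atoms. Then
$\sum_{x,z}B(x,z)\phi(\sigma x)\phi'(\sigma z)$ is independent of
$\sigma\in W$.
\end{lemma}

\begin{proof}
By \eqref{eq:spectrum} and $k=o(m)$, the projection $E$ onto such polynomials
is a spectral projection of $L_r$. So $EBE\in\calA$. By
Lemma~\ref{lem:flat}, $EBE$ is $W$-invariant on the pairs at distance at most
$3$.

Its rows have degree at most $3$. A polynomial of degree at most $3$ that
vanishes within distance $3$ of $x$ vanishes everywhere: restrict it to the
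cubes spanned at $x$ by disjoint exchanges. So $EBE$ is $W$-invariant.
\end{proof}

In the rest of this section, inner products are sums rather than averages.
For $B\in\calA$ let $B^z=B(\cdot,z)$. Fix a factor $s$. For a vertex $z$ and
an atom $\alpha\notin z$ of this factor, put
\[Y_\alpha=\sum_\gamma\bigl(1-(\alpha\,\gamma)\bigr),\qquad
Y_{(s)}=\tfrac12\sum_\alpha Y_\alpha,\]
where the sums range over the $m'=m-k$ atoms of the factor outside $z$. These
operators act on functions of $x$. The next lemma says that no single atom
has much more than its share of influence.

\begin{lemma}\label{lem:influence}
For $B\in\calA$, $\alpha$ in factor $s$, and any atom $\beta\ne\alpha$,
\[\sum_{z\ni\beta,\ z\not\ni\alpha}\la B^z,Y_\alpha B^z\ra
=O(1/m)\sum_{z\ni\beta}\la B^z,Y_{(s)}B^z\ra .\]
\end{lemma}

\begin{proof}
Let $Y$ be the sum of $1-\sigma$ over all transpositions $\sigma\in W$ that
fix $z$. Then $(YB^z)(x)$ is the sum of $B(x,z)-B(y,z)$ over the $y\sim x$
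with $\dist(y,z)=\dist(x,z)$. So $Y$, applied to each column, is a
self-adjoint operator on $\calA$. It commutes with $Y_\alpha$ and $Y_{(s)}$.
Both sides of the claim are therefore additive over its eigenspaces, and we
may assume that $B$ is an eigenvector.

Fix $z$. Let $j(x)\le k$ be the number of atoms of $x\setminus z$ in factor
$s$, and let $\chi$ be the indicator of $\alpha\in x$. Split $B^z$ into joint
eigenfunctions of $j$, $Y_{(s)}$ and $Y_\alpha$. The eigenvalues of $Y_{(s)}$
are $q(m'+1-q)$ with $0\le q\le j$. By Young's branching rule, the eigenvalue
$\zeta$ of $Y_\alpha$ is then $q$ or $m'+1-q$. Call the second kind of
component \emph{large}.

Distinct components differ in $j$ or in the eigenvalue of $Y-Y_\alpha$, and
both operators commute with $\chi$. So there are no cross terms in
$\la B^z,\chi B^z\ra$. For a component $\phi$, pair the equation
$Y_\alpha\phi=\zeta\phi$ with $\chi\phi$ and with $(1-\chi)\phi$. This gives
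$(m'-j-\zeta)\|\chi\phi\|^2=(j-\zeta)\|(1-\chi)\phi\|^2$, that is,
\[\|\chi\phi\|^2=\frac{j-\zeta}{m'-2\zeta}\,\|\phi\|^2 .\]
The fraction minus $j/m'$ is at least $1/2$ for large components, and at
least $-q/m'$ for the others. Hence
\begin{equation}\label{eq:large}
\la B^z,(\chi-j/m')B^z\ra\ge\tfrac12\|B^z_{\rm large}\|^2
-O(m^{-2})\la B^z,Y_{(s)}B^z\ra .
\end{equation}

Sum the left side over all $z$ with $\beta\in z$ and $\alpha\notin z$. The
result is the pairing of $B\circ B$ with a polynomial of degree $1$ in $x$
and at most $3$ in $z$. By Lemma~\ref{lem:marginal}, it is the same for all
$\alpha\ne\beta$ in the factor. Its sum over these $\alpha$ is zero, so it
vanishes. The lemma now follows from \eqref{eq:large} and
\[\la B^z,Y_\alpha B^z\ra\le m\|B^z_{\rm large}\|^2
+O(1/m)\la B^z,Y_{(s)}B^z\ra .\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $B\in\calA$. For an edge $(x,y)$, let $I$ be the sum of
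$(B(x,z)-B(y,z))^2$ over the $z$ with $\dist(x,z)=\dist(y,z)$. By coherence,
$I$ does not depend on the edge. Define $I'$ in the same way for $B^T$, and
put $J=I+I'$. We shall show that $I=O(\eps)J$. By symmetry $I'=O(\eps)J$ as
well, so eventually $J=0$, for all $B$. Then every distance is flat, and
Lemma~\ref{lem:flat} finishes the proof.

\step{A preliminary bound.}
We claim that, for every factor $s$ and every atom $\beta$,
\begin{equation}\label{eq:prelim}
\sum_{z\ni\beta}\la B^z,Y_{(s)}B^z\ra=O(k^2nJ).
\end{equation}
The left side is the sum of $(B(x,z)-B(y,z))^2$ over the edges $xy$ that
exchange two atoms of factor $s$, and the $z\ni\beta$ that avoid both atoms.
There are $O(nkm)$ such edges. Those with $\beta\in x\cap y$ form a fraction
at most $k/m$, so they contribute $O(k^2nI)$.

In each other term, replace $\beta$ in $z$ by an atom
$\beta'\notin x\cup y\cup z$, obtaining $z'$. The term is at most three times
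\[(B(x,z)-B(x,z'))^2+(B(y,z)-B(y,z'))^2+(B(x,z')-B(y,z'))^2 .\]
Average over the at least $m/2$ choices of $\beta'$. Each triple $(x,y,z')$
arises at most $k$ times, so the last summand contributes
$O(k/m)\cdot nkm\cdot I$. There are at most $kn$ edges $zz'$ that remove
$\beta$, and $x$ lies on at most $km$ edges in factor $s$. So the first two
summands contribute $O(1/m)\cdot km\cdot kn\cdot I'$. This proves
\eqref{eq:prelim}.

\step{The automorphism.}
We have $g\in S_m\wr S_d$. It fixes each factor, since otherwise it would
move at least half of the vertices. Let $T$ be the set of atoms it moves.
Choose $|T|/3$ or more disjoint pairs $\{\alpha,g\alpha\}$ in $T$. A vertex
containing exactly one atom of some pair is moved. The second moment method
gives $\eps=\Omega(\min(1,|T|k/m))$, so $|T|k/m=O(\eps)$.

Fix $a\in T$ and put $b=ga$. There are $(1-o(1))kn/m$ vertices $x$ with
$x\cap T=\{a\}$. For each of them, $y=gx$ is the neighbor obtained by
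exchanging $a$ and $b$. We sum the expression for $I$ over these edges. A
vertex $z$ occurring in it contains both or neither of $a,b$.

Suppose $z$ contains neither. If $z\cap T=\emptyset$, then $z$ is fixed and
the term vanishes. Otherwise $z$ contains some $\beta\in T$. Writing
$(a\,b)=(a\,\gamma)(b\,\gamma)(a\,\gamma)$ and averaging over $\gamma$, we get
\[\|B^z-(a\,b)B^z\|^2=O(1/m)\la B^z,(Y_a+Y_b)B^z\ra .\]
By Lemma~\ref{lem:influence} and \eqref{eq:prelim}, these terms total
$O(|T|k^2nJ/m^2)=O(\eps)\,(kn/m)\,J$.

Suppose $z$ contains both. Then
$B(x,z)-B(y,z)=B(y,gz)-B(y,z)$. The vertices $z$ and $gz$ both contain $b$.
So they are joined by a path of at most $|z\cap T|$ edges that exchange only
atoms of $T\setminus\{b\}$. These atoms lie outside $y$. Hence the sum over
$y$ is at most $|z\cap T|^2I'$. The sum of $|z\cap T|^2$ over all
$z\supseteq\{a,b\}$ is $O(k^2n/m^2)$. So these terms also total
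$O(\eps)\,(kn/m)\,J$.

Dividing by the number of edges gives $I=O(\eps)J$, as required.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{enumerate}
\item We have not estimated $\eps_*$. For large $n$, can it be taken close to
the constant $1/3$ that Liebeck and Saxl~\cite{LS} obtained for groups?

\item The proof needs an automorphism. Is there a condition on the
intersection numbers alone, satisfied by every PCC of small motion, that
implies Prop.~\ref{prop:integral}(D1) and (D2) and can be tested efficiently?
This would be relevant to the use of PCCs in isomorphism
testing~\cite{quasipoly}.

\item Lemma~\ref{lem:product} holds for every homogeneous coherent
configuration. Can it be used to describe the automorphisms of small support
in the imprimitive case?
\end{enumerate}

\end{document}
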